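\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, url}

\newtheorem{theo}{Theorem}[section]
\newtheorem{df}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Stallings type results in von Neumann algebras]{Stallings type decomposition results in von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

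\begin{abstract}
We show that $\ell^2$-cohomology produces free product decompositions of ${\rm II_1}$ factors. If a finitely generated non-amenable ICC group $\Gamma$ has an unbounded cocycle into $\ell^2(\Gamma)$ with finite second moment, then $L(\Gamma) \simeq L(\Gamma) \ast L(\F_\infty)$. This applies to every ICC hyperbolic group of conformal dimension less than $2$, including groups with Serre's property (FA). As an application, we turn many amalgamated free products over a diffuse abelian algebra into plain free products, and we prove that the von Neumann algebra of every non-abelian limit group is isomorphic to $L(\F_2)$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the \emph{existence} of free product decompositions of ${\rm II_1}$ factors. For groups, Bass-Serre theory describes to what extent a given splitting is unique, while Stallings' theorem \cite{stallings} constructs a splitting out of a non-zero class in $H^1(\Gamma, \Z\Gamma)$. Our main result (Theorem \ref{absorption} below) is an analog of the second statement for von Neumann algebras. Finitely supported cocycles get replaced by $\ell^2$-cocycles with a second moment, and the factor splits even when the group does not.

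The uniqueness side is well developed. After the work of Ozawa \cite{ozawa} and of Ioana, Peterson \& Popa \cite{ipp}, Chifan \& Houdayer \cite{CH} proved subalgebra and isomorphism theorems for amalgamated free products (AFP) whose components contain large commuting subalgebras. They also proved that non-amenable AFP factors over an abelian algebra are prime. See \cite{HU} for free products of arbitrary type. On the cohomological side, Peterson \cite{peterson} showed that if $\beta_1^{(2)}(\Gamma) > 0$, then $L(\Gamma)$ shares several properties of free products, such as primeness. These results leave open whether such factors simply \emph{are} free products.

Two recent results suggest that this happens often. Shlyakhtenko \cite{fuchsian} showed that the commutator is freely complemented in $L(\F_2)$ and deduced that orientable surface groups of genus at least $2$ give free group factors. OpenAI \cite{openai} proved that all free group factors are isomorphic. We obtain the following general criterion.

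A \emph{cocycle} on a finitely generated group $\Gamma$ will be a map $b : \Gamma \to \ell^2_\R(\Gamma)$ such that $b_{gh} = b_g + \lambda_g b_h$, where $\lambda$ is the left regular representation. Denoting by $|\cdot|$ a word length, we say that $b$ has \emph{finite second moment} if
\begin{equation*}
\sum_{k \in \Gamma} |k|^2 \, |b_g(k)|^2 < \infty, \quad \forall g \in \Gamma.
\end{equation*}
It is enough to check this on generators. Recall that a non-amenable group $\Gamma$ has an unbounded cocycle iff $\beta_1^{(2)}(\Gamma) > 0$ \cite{BV}.

\begin{theo}[Key absorption result]\label{absorption}
Let $\Gamma$ be a finitely generated non-amenable ICC group which admits an unbounded cocycle with finite second moment. Then
\begin{equation*}
L(\Gamma) \simeq L(\Gamma) \ast L(\F_\infty).
\end{equation*}
If the cocycle vanishes on a subgroup $\Lambda < \Gamma$, the isomorphism can be taken to be the identity on $L(\Lambda)$.
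\end{theo}

For free groups this gives back the theorem of \cite{openai}. We do not use that theorem, but we owe to \cite{openai} the underlying strategy: a cocycle defines a flow which barely moves the generators and moves a long word a lot, and such perturbations can be iterated. Two difficulties appear for a general group. The cocycle has infinite support, so the vector field is not polynomial and its flow has to preserve the relations of $\Gamma$. Moreover $\beta_1^{(2)}(\Gamma)$ may be arbitrarily small, so a long word can only be moved in a small proportion of all directions. The proof has three ingredients.

\begin{enumerate}
\item A cocycle defines a derivation on the algebraic free product of $\C\Gamma$ with any tracial von Neumann algebra. A commutator estimate against the length of reduced words shows that it is essentially skew-adjoint when the second moment is finite. It then generates a group of automorphisms. For earlier constructions of trace-preserving flows and deformations in free probability, see \cite{cyclo, lower, dabrowski}.

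\item We choose the long word along a random walk and cut it by a small projection. Spectral gap for the conjugation action shows that the velocity of this corner is almost a circular element.

\item Composing many short flows driven by free copies of the noise, the corner follows a circular Ornstein-Uhlenbeck process and forgets its initial value. It ends up close to a free generator of $L(\F_\infty)$. A Baire category argument concludes.
\end{enumerate}

The moment condition follows from a mild spectral assumption. Let $\Gamma = \langle \Sigma \mid \mathcal{R} \rangle$ be a finite presentation, $d : \ell^2(\Gamma)^\Sigma \to \ell^2(\Gamma)^{\mathcal{R}}$ the coboundary map of its Cayley complex, and $\mu$ the spectral measure of $d^*d$ w.r.t. the von Neumann trace. We say that the presentation has \emph{finite Green function} if $\int_{(0, \infty)} x^{-1} \, {\rm d}\mu(x) < \infty$. This holds for instance if $0$ is isolated in the spectrum of the Laplacian on $1$-cochains.

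\begin{theo}[W$^*$ Stallings theorem]\label{stallingsvN}
Let $\Gamma$ be an ICC group having a finite presentation with finite Green function. Consider the following conditions:
\begin{enumerate}
\item $\beta_1^{(2)}(\Gamma) > 0$.
\item $L(\Gamma) \simeq L(\Gamma) \ast L(\F_\infty)$.
\item $L(\Gamma)$ is a free product of two diffuse tracial von Neumann algebras.
\end{enumerate}
Then $(1) \Longrightarrow (2) \Longrightarrow (3)$. If $\Gamma$ is sofic, the three conditions are equivalent.
\end{theo}

The moment condition also follows from geometry. The \emph{conformal dimension} of a hyperbolic group is the infimum of the $Q$ such that its boundary carries an Ahlfors $Q$-regular metric quasisymmetric to a visual metric.

\begin{cor}\label{hyperbolic}
Let $\Gamma$ be an ICC hyperbolic group of conformal dimension less than $2$. Then $L(\Gamma) \simeq L(\Gamma) \ast L(\F_\infty)$.
\end{cor}

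\begin{cor}\label{kleinian}
Let $\Gamma < \operatorname{Isom}(\mathbf{H}^3)$ be an ICC convex cocompact group. Then $L(\Gamma)$ is a free product of two diffuse tracial von Neumann algebras iff $\mathbf{H}^3/\Gamma$ is not compact.
\end{cor}

In particular, the threshold $2$ in Corollary \ref{hyperbolic} is sharp. An example covered by both corollaries is the Coxeter group $\langle s_1, \dots, s_4 \mid s_i^2, (s_is_j)^4 \rangle$. It has property (FA), its boundary is a Sierpi\'nski carpet, and yet its factor is a free product.

The same flows allow us to \emph{remove an amalgamation}. Recall that a \emph{limit group} is a finitely generated fully residually free group.

\begin{theo}[AFP over abelian that are plain free products]\label{amalgam}
Let $\Gamma$ be a non-abelian group which is either a limit group or a torsion-free hyperbolic group of conformal dimension less than $2$. Let $C < \Gamma$ be a cyclic subgroup which is maximal abelian. Then
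\begin{equation*}
\big( L(C) \subset L(\Gamma) \big) \simeq \big( L(\Z) \subset L(\Z) \ast L(\Gamma) \big).
\end{equation*}
Consequently $L(\Gamma) \ast_{L(C)} P \simeq L(\Gamma) \ast P$, for any tracial von Neumann algebra $P \supset L(C)$.
\end{theo}

Thus, for \emph{every} $w \in \F_n$ which is not a proper power, some automorphism of $L(\F_n)$ carries $L(\langle w \rangle)$ onto a generator MASA. Theorem \ref{amalgam} shows that this family of AFP, which are prime by \cite{CH}, retains no information about the amalgam. This contrasts with the isomorphism theorem of \cite{CH}. Removing amalgamations repeatedly, we get:

\begin{theo}[Factors of limit groups]\label{limit}
Let $\Gamma$ be a non-abelian limit group. Then $L(\Gamma) \simeq L(\F_2)$.
\end{theo}

In particular, all finitely generated groups with the same universal theory as $\F_2$ have the same ${\rm II_1}$ factor. We prove in fact a more general version (see Theorem \ref{hierarchy}).

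We do not know whether the moment condition in Theorem \ref{absorption} can be dropped, so the case of an arbitrary ICC group with $\beta_1^{(2)}(\Gamma) > 0$ is not settled here. Nor do we know whether all the factors in Corollary \ref{hyperbolic} are free group factors.

{\bf Conventions and notations.} All von Neumann algebras come with a faithful normal tracial state $\tau$, which embeddings and automorphisms preserve. ICC (infinite conjugacy class) groups are non-trivial. We write $(u_g)$ for the canonical unitaries and identify $\ell^2(\Gamma)$ with $L^2(L(\Gamma))$. The cocycle identity then reads $b_{gh} = b_g + u_g b_h$. An element is \emph{real} if its Fourier coefficients are real. If $b$ is a cocycle and $a \in L(\Gamma)$ is real, then $ba : g \mapsto b_g a$ is a cocycle. The \emph{coboundary} of $\xi$ is the cocycle $g \mapsto (u_g - 1)\xi$.

Section \ref{flows} constructs the flows. Section \ref{key} contains the proof of Theorem \ref{absorption}. In Section \ref{betti}, we deduce Theorem \ref{stallingsvN} and the two corollaries. Section \ref{afp} is devoted to Theorems \ref{amalgam} and \ref{limit}.

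\section{Flows associated with cocycles}\label{flows}

\subsection{Notation}

Let $\Gamma$ be a group with a finite symmetric generating set $\Sigma$ containing $e$, and write $N = L(\Gamma)$. Let $A$ be a tracial von Neumann algebra and $S = S^* \in A$ with $\tau(S) = 0$. In $M = N \ast A$ the elements $u_k S u_k^*$ are free and centered. By Voiculescu's inequality \cite{addition},
\begin{equation*}
s(\xi) := \sum_{k \in \Gamma} \xi(k) \, u_k S u_k^*
\end{equation*}
is a self-adjoint element of $M$ for every $\xi \in \ell^2_\R(\Gamma)$. Denote by $\mathcal{M} \subset M$ the algebraic free product of $\C\Gamma$ and $A$. Since $u_g s(\xi) u_g^* = s(u_g\xi)$, a cocycle $b$ defines a $\ast$-preserving derivation $\delta : \mathcal{M} \to M$ by
\begin{equation*}
\delta(u_g) = \ri \, s(b_g) u_g, \quad \delta(a) = 0, \quad \forall g \in \Gamma, \forall a \in A.
\end{equation*}

For $g, k \in \Gamma$, put $\Delta_g(k) = 1 + |k| + |k^{-1}g| - |g|$. Note that $1 \leq \Delta_g(k) \leq 1 + 2|k^{-1}g|$.

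\begin{prop}\label{moment}
If $b$ has finite second moment, there exists $K_0 > 0$ such that
\begin{equation*}
\sum_{k \in \Gamma} |b_g(k)|^2 \Delta_g(k) \leq K_0 |g|, \quad \forall g \in \Gamma.
\end{equation*}
\end{prop}

\begin{proof}
Write $g = s_1 \cdots s_m$ with $m = |g| \geq 1$, and $g_j = s_1 \cdots s_j$. Fix $k$. For $0 \leq j < m$ put $r_j = |g_j^{-1}k|$, and let $r = r_{j_0}$ be the smallest of these numbers. Then $\Delta_g(k) \leq 1 + 2r$. Moreover $|j - j_0| \leq r_j + r \leq 2r_j$, so that
\begin{equation*}
\sum_j (1 + r_j)^{-2} \leq \sum_{i \in \Z} \big(1 + \max(r, |i|/2)\big)^{-2} \leq \frac{8}{1 + r}.
\end{equation*}
Since $b_g(k) = \sum_j b_{s_{j + 1}}(g_j^{-1}k)$, the Cauchy-Schwarz inequality gives
\begin{equation*}
|b_g(k)|^2 \Delta_g(k) \leq 16 \sum_j (1 + |g_j^{-1}k|)^2 \, |b_{s_{j + 1}}(g_j^{-1}k)|^2.
\end{equation*}
It remains to sum over $k$.
\end{proof}

\subsection{Integration of the derivation}

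\begin{theo}\label{flow}
Assume that $b$ has finite second moment. Then $\delta$ is essentially skew-adjoint on $L^2(M)$ and the unitaries $\alpha_t = \exp(t \overline{\delta})$ restrict to automorphisms of $M$. Moreover:
\begin{enumerate}
\item $\alpha_t$ is the identity on $A$, and $\alpha_t(u_g) = u_g$ if $b_g = 0$.
\item $\alpha_t(u_g) = \exp(\ri t S) u_g$ if $b_g = 1$.
\item $E_N(\alpha_t(u_g)) \in \C u_g$, for any $g \in \Gamma$.
\end{enumerate}
\end{theo}

\begin{proof}
{\bf Step (1) : The operator $D = -\ri\delta$ is symmetric.}

Call a tuple $\bg = (g_0, \dots, g_n)$, $n \geq 0$, \emph{admissible} if $g_j \neq e$ for $0 < j < n$. Then $L^2(M) = \bigoplus_{\bg} \mathcal{H}_\bg$, where $\mathcal{H}_\bg \simeq (L^2(A) \ominus \C)^{\otimes n}$ is spanned by the words
\begin{equation*}
u_{g_0} a_1 u_{g_1} \cdots a_n u_{g_n}, \quad a_j \in A \ominus \C.
\end{equation*}
On such a word, $D$ is the sum over $j$ and $k$ of the substitutions
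\begin{equation*}
u_{g_j} \longmapsto b_{g_j}(k) \, u_k S u_{k^{-1}g_j}.
\end{equation*}
Let $D_+$ be the sum of those substitutions which produce an admissible tuple. The remaining ones correspond to $k = e$, $j > 0$, or to $k = g_j$, $j < n$. Grouped in pairs, they replace one letter $a_j$ by
\begin{equation}\label{letter}
b_{g_j}(e) \, a_j S + b_{g_{j - 1}}(g_{j - 1}) \, S a_j.
\end{equation}
The centered parts of (\ref{letter}) define an operator $D_0$, which is bounded and self-adjoint on each $\mathcal{H}_\bg$. By the cocycle identity, the trace of (\ref{letter}) equals $b_{g_{j - 1}g_j}(g_{j - 1}) \tau(Sa_j)$. It vanishes if $g_{j - 1}g_j = e$, and otherwise it is the coefficient with which the formal adjoint $D_-$ of $D_+$ deletes $a_j$. Hence $D = D_+ + D_0 + D_-$ is symmetric. As $D$ is bounded on each $\mathcal{H}_\bg \cap \mathcal{M}$, we may take for its domain the algebraic direct sum of the $\mathcal{H}_\bg$, without changing its closure.

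{\bf Step (2) : Using the second moment to get essential self-adjointness.}

Put $\ell(\bg) = \sum_j (1 + |g_j|)$. Let $\chi$ be equal to $1$ on $[0, 1]$, affine on $[1, 2]$ and zero on $[2, \infty)$. For $R \geq 1$, let $\chi_R$ be the operator acting on $\mathcal{H}_\bg$ as the scalar $\chi(\ell(\bg)/R)$. Its range lies in a finite sum of spaces $\mathcal{H}_\bg$.

\begin{claim}\label{commutator}
$\|[\chi_R, D_+]\|^2 \leq 12 K_0 \|S\|_2^2$, for any $R \geq 1$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{commutator}$]
Consider a substitution $(\bg, j, k)$ producing the admissible tuple $\bg'$. We have $\ell(\bg') - \ell(\bg) = \Delta_{g_j}(k)$. Define its \emph{weight} as $m = \min(\Delta_{g_j}(k), R)$. In the commutator, this substitution is multiplied by a scalar of modulus at most $m/R$, which is zero unless $\ell(\bg) \leq 2R$. We only keep substitutions with $\ell(\bg) \leq 2R$.

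Fix $\bg' = (g_0', \dots, g_{n + 1}')$. For each $j$, at most one substitution $(\bg, j, k)$ produces $\bg'$, and its weight is at most $\min(1 + 2|g'_{j + 1}|, R)$. If $\bg'$ is produced at all, then all but two of its entries are entries of a tuple $\bg$ with $\ell(\bg) \leq 2R$. So the total weight of the substitutions producing $\bg'$ is at most $2R + 4R$. Apply the Cauchy-Schwarz inequality with these weights in each $\mathcal{H}_{\bg'}$. For $\xi = \sum \xi_\bg$, we get
\begin{eqnarray*}
\|[\chi_R, D_+]\xi\|_2^2 & \leq & 6R \, \|S\|_2^2 \sum_{\ell(\bg) \leq 2R} \|\xi_\bg\|_2^2 \sum_{j, k} |b_{g_j}(k)|^2 \, \frac{\Delta_{g_j}(k)}{R^2} \\
& \leq & 12 K_0 \|S\|_2^2 \, \|\xi\|_2^2,
\end{eqnarray*}
by Proposition \ref{moment}.
\end{proof}

Since $D_0$ commutes with $\chi_R$ and $D_-$ is the formal adjoint of $D_+$, the operators $[\chi_R, D]$ are uniformly bounded. Let $\xi \in \dom(D^*)$. Then $\chi_R\xi \to \xi$, and $D\chi_R \xi = \chi_R D^*\xi + [\chi_R, D]^*\xi$ stays bounded. The graph of $\overline{D}$ being weakly closed, $\xi \in \dom(\overline{D})$. Thus $\overline{D}$ is self-adjoint.

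{\bf Step (3) : The unitaries $\alpha_t$ are automorphisms.}

This step is classical (compare \cite[Section 3.2]{BR}). By symmetry and since $\delta(1) = 0$, we have $\tau \circ \delta = 0$. For $x = x^* \in \mathcal{M}$, this gives $\tau(x^j \delta(x)) = 0$ for all $j \geq 0$. Hence $\tau(x_- \delta(x)) = 0$, where $x_-$ is the negative part of $x$. The map $x \mapsto x_-$ is $\|\cdot\|_2$-continuous, so the same holds for any self-adjoint $x \in \dom(\overline{\delta})$.

Let $y \in L^2(M)_+$, $r \in \R$ and $x = (1 - r\overline{\delta})^{-1}y$. Then $x$ is self-adjoint and $0 \leq \tau(x_-y) = -\|x_-\|_2^2$, so that $x \geq 0$. Therefore $\alpha_t = \lim_n (1 - t\overline{\delta}/n)^{-n}$ preserves positivity. It also fixes $1$, and the argument applies to matrices over $M$. So $\alpha_t$ restricts to a trace-preserving unital completely positive map on $M$ with completely positive inverse $\alpha_{-t}$. Such a map is an automorphism.

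Assertion $(1)$ is clear. If $b_g = 1$, then $\frac{\rm d}{{\rm d}t}\alpha_t(u_g) = \ri S\alpha_t(u_g)$, whence $(2)$. Finally, $D$ preserves the product $g_0 \cdots g_n$, whence $(3)$.
\end{proof}

\section{Key absorption theorem}\label{key}

\subsection{Notation}

Throughout this section, $\Gamma$ and $\Lambda$ are as in Theorem \ref{absorption} (possibly $\Lambda = \{e\}$), and $N = L(\Gamma)$. Denote by $Z$ the space of cocycles with finite second moment which vanish on $\Lambda$. It is a right $\R\Gamma$-module and contains an unbounded cocycle. Put $\|b\|_\Sigma = \max_{s \in \Sigma}\|b_s\|_2$. Write $\mathcal{P} = N \overline{\otimes} N^{\op}$, and let $\pi : N \to \mathcal{P}$ be the embedding given by $\pi(u_g) = u_g \otimes (u_g^*)^{\op}$.

We use the functoriality of operator-valued semicircular systems in the following form (see \cite{semicircular} and \cite[Section 3]{KV}). Let $(S_i)$ be a free semicircular family of variance $1$, free from $N$, and let $J$ be the adjoint map on $\mathcal{H} = \bigoplus_i \overline{NS_iN}$. \emph{Every $N$-bimodular unitary of $\mathcal{H}$ commuting with $J$ extends to an automorphism of $N \ast W^*((S_i)_i)$ which is the identity on $N$.} We call such automorphisms \emph{rotations}. For a single variable $S$, the map $x \otimes y^{\op} \mapsto xSy$ identifies $L^2(\mathcal{P})$ with $\overline{NSN}$, and $\pi(\xi)$ with $s(\xi)$.

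\subsection{Spectral gap and long words}

Since $\beta_1^{(2)}(\Gamma) > 0$, the ICC group $\Gamma$ is not inner amenable \cite{CSU}. So there is no conjugation invariant mean on $\Gamma \setminus \{e\}$, and hence none on $\Gamma^2 \setminus \{(e, e)\}$ for the diagonal conjugation. As $e \in \Sigma$, it follows that the self-adjoint operator $\Phi = \frac{1}{|\Sigma|}\sum_{s \in \Sigma}\Ad \pi(u_s)$ has norm $r < 1$ on $L^2(\mathcal{P}) \ominus \C$.

\begin{prop}\label{longword}
There exists $K > 0$ with the following property. For any non-zero projection $P \in \mathcal{P}$ and any $\eta > 0$, there exist $b \in Z$, $w \in \Gamma$ and a real element $a \in N$ such that
\begin{equation*}
\|b\|_\Sigma < \eta, \quad \|b_w - a\|_2 < \eta, \quad \|P\pi(aa^*)P - P\|_2 \leq 3K^2\tau(P).
\end{equation*}
\end{prop}

\begin{proof}
Take an unbounded $b^0 \in Z$. By non-amenability, $\sum_{s \in \Sigma}(1 - u_s)$ is invertible. Subtracting a coboundary from $b^0$, we thus get a non-zero cocycle $h$ with $\sum_s h_s = 0$. Multiply both cocycles on the right by a large spectral projection of $\sum_s h_s^*h_s$ (which is real) and by a scalar. We may then assume that
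\begin{equation*}
h_s \in N, \quad \sum_{s \in \Sigma}h_s = 0, \quad \frac{1}{|\Sigma|}\sum_{s \in \Sigma}\|h_s\|_2^2 = 1,
\end{equation*}
that $b^0 - h$ is a coboundary, and that $b^0$ is a pointwise $\|\cdot\|_2$-limit of elements of $Z$. The last point follows from Kaplansky's density theorem. Put $K = \max_s\|h_s\|_\infty$.

Let $s_1, s_2, \dots$ be independent uniform elements of $\Sigma$, with filtration $(\mathcal{F}_j)$. Put $X_j = s_1 \cdots s_j$ and
\begin{equation*}
d_j = \pi(u_{X_{j - 1}}h_{s_j}), \quad Y_n = \pi(h_{X_n}) = d_1 + \cdots + d_n.
\end{equation*}
The $d_j$ are martingale differences of operator norm at most $K$, and
\begin{equation}\label{expand}
Y_nY_n^* = \sum_{j \leq n} d_jd_j^* + \sum_{j \leq n} d_jY_{j - 1}^* + \sum_{j \leq n} Y_{j - 1}d_j^*.
\end{equation}
For $i < j$, the spectral gap gives $\|\E(d_jd_j^* \mid \mathcal{F}_i) - 1\|_2 \leq K^2r^{j - i - 1}$. Therefore
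\begin{equation}\label{diagonal}
\E \Big\| \frac1n\sum_{j \leq n}d_jd_j^* - 1 \Big\|_2^2 \to 0.
\end{equation}

We now estimate the second sum in (\ref{expand}). Let $m = \lceil n^{1/4} \rceil$, $m < j \leq n$ and $i = j - m - 1$. Put $P_i = \pi(u_{X_i})^*P\pi(u_{X_i})$ and $V = Y_i^*PY_i$. We have $\|V\|_2 \leq K^2n^2$, and $\E\,\tau(V) = \sum_{l \leq i}\E\|Pd_l\|_2^2 \leq nK^2\tau(P)$. Conditioning on $\mathcal{F}_i$, we obtain
\begin{eqnarray*}
\E\|Pd_jY_i^*P\|_2^2 & = & \E\,\tau(d_j^*Pd_j \, V) \\
& = & \frac{1}{|\Sigma|}\sum_{s \in \Sigma}\E\,\tau\big(\Phi^m(P_i) \, \pi(h_s)V\pi(h_s)^*\big) \\
& \leq & nK^4\tau(P)^2 + r^mK^4n^2.
\end{eqnarray*}
Moreover $\|Y_{j - 1} - Y_i\|_\infty \leq mK$, and $\|Y_{j - 1}\|_\infty \leq mK$ when $j \leq m$. Since $m^2 = o(n)$, we get
\begin{equation*}
\E\|Pd_jY_{j - 1}^*P\|_2^2 \leq 2nK^4\tau(P)^2 + o(n),
\end{equation*}
uniformly in $j \leq n$. These terms are martingale differences, hence mutually orthogonal. Together with (\ref{expand}) and (\ref{diagonal}), this yields
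\begin{equation*}
\limsup_n \E\Big\| \frac1n PY_nY_n^*P - P \Big\|_2^2 \leq 8K^4\tau(P)^2.
\end{equation*}

For $n$ large, there is thus a value $w$ of $X_n$ such that $a = n^{-1/2}h_w$ satisfies the third inequality of the statement. Since $b^0 - h$ is bounded, the cocycle $n^{-1/2}b^0$ satisfies the first two. It remains to approximate it on $\Sigma \cup \{w\}$ by an element of $Z$.
\end{proof}

Let $A = W^*(S, S')$ be generated by two free semicircular variables of variance $1$, i.e. by the circular element $c = (S + \ri S')/\sqrt{2}$. We apply Section \ref{flows} to the pair $(A, S)$.

\begin{prop}\label{circular}
There exist $C, \varepsilon_0 > 0$ with the following property. For any projection $p \in N$ of trace $0 < \varepsilon \leq \varepsilon_0$ and any $\eta > 0$, there exist $b \in Z$, $w \in \Gamma$ and a rotation $\beta$ of $N \ast A$ such that
\begin{equation*}
\|b\|_\Sigma \leq \eta, \quad \|b_w\|_2 = 1, \quad \|p\beta(c) - \ri \, p \, s(b_w)u_w\|_2 \leq C\varepsilon.
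\end{equation*}
\end{prop}

Note that both vectors in the last expression have norm $\sqrt{\varepsilon}$.

\begin{proof}
Let $P = 1 - (1 - p) \otimes (1 - p)^{\op}$, so that $\tau(P) \leq 2\varepsilon$. Take $b, w, a$ given by Proposition \ref{longword} for the tolerance $\min(\eta/2, \varepsilon)$. The subbimodule $L^2(\mathcal{P})P$ of $\overline{NSN}$ is generated by $pS$ and $Sp$, hence is $J$-invariant. Let $T$ be the right multiplication by $P\pi(a)$. It is the projection onto this subbimodule, followed by the bimodular map $S \mapsto s(a)$. So $T$ commutes with $J$ and $T(pS) = p\,s(a)$. Write $T = V|T|$ for the polar decomposition. The unitary
\begin{equation*}
\begin{pmatrix} V & 1 - VV^* \\ 1 - V^*V & V^* \end{pmatrix}
\end{equation*}
of $\overline{NSN} \oplus \overline{NS'N}$ defines a rotation $\beta_1$, and
\begin{equation*}
\|\beta_1(pS) - p\,s(a)\|_2 = \|(1 - |T|)(pS)\|_2 \leq \|(1 - T^*T)(pS)\|_2 \leq 6K^2\varepsilon.
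\end{equation*}

The bimodule generated by $pS(1 - p)$ and $pS'(1 - p)$ is orthogonal to its image under $J$. Acting on it by a scalar $2 \times 2$ unitary matrix, we get a rotation $\beta_2$ with $\beta_2(pc(1 - p)) = pS(1 - p)$. As $\|pcp\|_2 = \|pSp\|_2 = \varepsilon$, we have $\|\beta_2(pc) - pS\|_2 \leq 2\varepsilon$. Likewise $\overline{NcN}$ is orthogonal to its image under $J$, so there is a rotation $\beta_3$ with $\beta_3(c) = \ri \, cu_w$. For $\beta = \beta_1\beta_2\beta_3$ and $C_1 = 6K^2 + 3$, we obtain
\begin{equation*}
\|p\beta(c) - \ri \, p \, s(b_w)u_w\|_2 \leq C_1\varepsilon.
\end{equation*}
The two vectors have norms $\sqrt{\varepsilon}$ and $\sqrt{\varepsilon}\|b_w\|_2$, so $|1 - \|b_w\|_2| \leq C_1\sqrt{\varepsilon}$. Take $\varepsilon_0 = (2C_1)^{-2}$ and $C = 2C_1$, and divide $b$ by $\|b_w\|_2$.
\end{proof}

\subsection{Proof of the absorption theorem}

\begin{proof}[Proof of Theorem $\ref{absorption}$]
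Let $(A_j, c_j)_{j \geq 1}$ be copies of $(A, c)$. Write
\begin{equation*}
M_n = N \ast A_1 \ast \cdots \ast A_n, \quad M = N \ast A_1 \ast A_2 \ast \cdots = N \ast L(\F_\infty).
\end{equation*}
Automorphisms of a partial free product containing $N$ are extended by the identity on the remaining $A_j$. Denote by $\mathcal{G}$ the group of automorphisms of $M$ which are the identity on $L(\Lambda)$. Distances are taken w.r.t. $\|\cdot\|_2$.

{\bf Step (1) : Capturing a corner of one generator.}

\begin{claim}\label{corner}
Let $p \in N$ be a projection of trace $0 < \varepsilon \leq \varepsilon_0$, let $F \subset N$ be finite and let $\eta_0 > 0$. There exists $\theta \in \mathcal{G}$ such that $\|\theta(x) - x\|_2 \leq \eta_0$ for any $x \in F$, and $\dist(pc_1, \theta(N)) \leq (C + 3)\varepsilon$.
\end{claim}

\begin{proof}[Proof of Claim $\ref{corner}$]
Fix $\sigma > 0$ with $\exp(-\sigma/2) < \varepsilon$. Take $b, w, \beta$ as in Proposition \ref{circular}, for a value of $\eta$ specified below. Let $(\alpha_t)$ be the flow on $N \ast A$ given by Theorem \ref{flow}. For $n \geq 1$, put $\kappa = \sqrt{\sigma/n}$ and write $E_N(\alpha_\kappa(u_g)) = \phi(g)u_g$. The number $\phi(g)$ is real, because the automorphism $S \mapsto -S$ conjugates $\alpha_\kappa$ to $\alpha_{-\kappa}$. Denote by $\alpha^{(j)}$ and $\beta^{(j)}$ the copies of $\alpha_\kappa$ and $\beta$ on $N \ast A_j$, and put
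\begin{equation*}
\Theta_j = \alpha^{(1)} \circ \cdots \circ \alpha^{(j)} \in \mathcal{G}, \quad \Theta_0 = \id.
\end{equation*}
We use two facts repeatedly: $\Theta_{j - 1}$ globally preserves $M_{j - 1}$ and $M_j$, and $(N \ast A_j) \ominus N$ is orthogonal to $M_{j - 1}$.

They first imply $E_N(\Theta_j(u_g)) = \phi(g)^ju_g$. So for $j \leq n$,
\begin{equation*}
\|\Theta_j(u_g) - u_g\|_2^2 = 2(1 - \phi(g)^j) \leq n\|\alpha_\kappa(u_g) - u_g\|_2^2 \leq \sigma\|b_g\|_2^2 \leq \sigma\eta^2|g|^2.
\end{equation*}
By density of $\C\Gamma$, we may fix $\eta$ (and hence $b, w, \beta$) independently of $n$, such that
\begin{equation}\label{small}
\|\Theta_j(x) - x\|_2 \leq \min(\eta_0, \varepsilon/8), \quad \forall x \in F \cup \{p\}, \forall j \leq n.
\end{equation}

Now let $n \to \infty$. Write $\phi = \phi(w)$ and $\alpha_\kappa(u_w) = \phi u_w + \kappa z$, with $E_N(z) = 0$. Since $\|\delta(u_w)\|_2 = 1$, we have $\phi = 1 - \kappa^2/2 + o(\kappa^2)$ and $\|z - \ri \, s(b_w)u_w\|_2 \to 0$. Let $z_j$ be the copy of $z$ in $N \ast A_j$. By induction,
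\begin{equation*}
\Theta_n(u_w) = \phi^nu_w + \sum_{j = 1}^n t_j\Theta_{j - 1}(z_j), \quad \mbox{where } t_j = \kappa\phi^{n - j}.
\end{equation*}
Here $\phi^n \to \exp(-\sigma/2)$ and $\sum_j t_j^2 \to 1 - \exp(-\sigma)$. For $n$ large, we thus have $|\phi^n| \leq \varepsilon$, and $t := (\sum_j t_j^2)^{1/2}$ lies in $[1 - \varepsilon, 1]$.

Put $\tilde{c}_j = \Theta_{j - 1}(\beta^{(j)}(c_j))$. The vectors $p(\Theta_{j - 1}(z_j) - \tilde{c}_j) \in M_j \ominus M_{j - 1}$ are pairwise orthogonal. Since $\|s(b_w)\|_\infty = \|c\|_\infty = 2$, Proposition \ref{circular} and (\ref{small}) give, for $n$ large and all $j \leq n$,
\begin{eqnarray*}
\|p(\Theta_{j - 1}(z_j) - \tilde{c}_j)\|_2 & = & \|\Theta_{j - 1}^{-1}(p) \, (z_j - \beta^{(j)}(c_j))\|_2 \\
& \leq & C\varepsilon + 4\|\Theta_{j - 1}(p) - p\|_2 + \|z - \ri \, s(b_w)u_w\|_2 \\
& \leq & (C + 1)\varepsilon.
\end{eqnarray*}
Consequently,
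\begin{equation}\label{OU}
\Big\| p\,\Theta_n(u_w) - p\sum_{j = 1}^n\frac{t_j}{t}\,\tilde{c}_j \Big\|_2 \leq (C + 1)\varepsilon + 2\varepsilon^{3/2} \leq (C + 2)\varepsilon.
\end{equation}

Write $M_j = M_{j - 1} \ast_N (N \ast A_j)$. The automorphism $\Theta_{j - 1} \circ (\id \ast_N \beta^{(j)})$ of $M_j$ globally preserves $M_{j - 1}$ and sends $c_j$ to $\tilde{c}_j$. Thus $\tilde{c}_j$ is circular and $M_j = M_{j - 1} \ast W^*(\tilde{c}_j)$. It follows that there is $\Psi \in \Aut(M_n)$, equal to the identity on $N$, with $\Psi(c_j) = \tilde{c}_j$ for all $j \leq n$. Let $\rho$ be a rotation with $\rho(c_1) = \sum_j (t_j/t)c_j$, and define
\begin{equation*}
\theta = (\Psi\rho)^{-1} \circ \Theta_n \in \mathcal{G}.
\end{equation*}
Since $\Psi\rho$ is the identity on $N$, we have $\|\theta(x) - x\|_2 = \|\Theta_n(x) - x\|_2$ for $x \in N$. Finally (\ref{small}) and (\ref{OU}) give $\|\theta(pu_w) - pc_1\|_2 \leq (C + 3)\varepsilon$.
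\end{proof}

{\bf Step (2) : Capturing finitely many generators at once.}

Fix a finite set $F \subset N$, an integer $k \geq 1$ and an integer $m \geq 1/\varepsilon_0$. Let $p_1, \dots, p_m \in N$ be projections of trace $1/m$ with sum $1$. Split the family $(c_j)$ into $km$ infinite subfamilies, indexed by the pairs $(l, i)$ with $l \leq k$ and $i \leq m$. Pick an element $c_{l, i}$ in each of them. For fixed $i$, the bimodules $\overline{Np_ic_jN}$ can be permuted arbitrarily, and the permutation may depend on $i$. So there is a rotation $\gamma$ with
\begin{equation*}
\gamma(c_l) = \sum_{i = 1}^m p_ic_{l, i}, \quad \forall l \leq k.
\end{equation*}

Order the pairs and apply Claim \ref{corner} to each subfamily in turn. We get $y_{l, i} \in N$ and $\theta_{l, i} \in \mathcal{G}$, equal to the identity on the other subfamilies, with
\begin{equation*}
\|\theta_{l, i}(y_{l, i}) - p_ic_{l, i}\|_2 \leq (C + 3)/m.
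\end{equation*}
We require $\theta_{l, i}$ to move by at most $\eta_0$ the elements of $F$, the projections $p_1, \dots, p_m$ and all the previously chosen $y$'s. Let $\theta$ be the composition of the $\theta_{l, i}$, written from left to right in the order of their construction. The factors to the right of $\theta_{l, i}$ almost fix $y_{l, i}$. Those to its left fix $c_{l, i}$ and almost fix $p_i$. Hence, for $\eta_0$ small enough, $\theta$ moves the elements of $F$ by at most $1/m$, and
\begin{equation*}
\|\theta(p_iy_{l, i}) - \theta(p_i)c_{l, i}\|_2 \leq (C + 4)/m, \quad \sum_i\|(\theta(p_i) - p_i)c_{l, i}\|_2 \leq 1/m.
\end{equation*}
The projections $\theta(p_i)$ being orthogonal, we obtain $\dist(\gamma(c_l), \theta(N)) \leq (C + 5)/\sqrt{m}$, for any $l \leq k$.

Replace $\theta$ by $\gamma^{-1}\theta$ and let $F, k, m$ grow. We get a sequence $(\theta_n)$ in $\mathcal{G}$ such that $\theta_n \to \id$ pointwise on $N$, and $\dist(c_l, \theta_n(N)) \to 0$ for every $l$. The set of $x \in M$ with $\|x - E_{\theta_n(N)}(x)\|_2 \to 0$ is a $\|\cdot\|_2$-closed $\ast$-subalgebra of $M$. It contains $N$ and all the $c_l$. Thus
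\begin{equation}\label{capture}
\dist(x, \theta_n(N)) \to 0, \quad \forall x \in M.
\end{equation}

{\bf Step (3) : Using the Baire category theorem to conclude.}

The embeddings $N \to M$ form a Polish space for pointwise $\|\cdot\|_2$-convergence. Let $\mathcal{E}$ be the closure of $\{\theta_{|N} : \theta \in \mathcal{G}\}$. For $x \in M$ and $\varepsilon > 0$, the set of $\iota \in \mathcal{E}$ with $\dist(x, \iota(N)) < \varepsilon$ is open. It is also dense. Indeed, given $\theta \in \mathcal{G}$, we have $\theta\theta_n \to \theta$ on $N$, and $\dist(x, \theta\theta_n(N)) \to 0$ by (\ref{capture}) applied to $\theta^{-1}(x)$. Since $L^2(M)$ is separable, some $\iota \in \mathcal{E}$ has $\|\cdot\|_2$-dense range. It is then an isomorphism from $N$ onto $M$, equal to the identity on $L(\Lambda)$.
\end{proof}

\section{Applications to groups with positive first $\ell^2$-Betti number}\label{betti}

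\subsection{The W$^*$ Stallings theorem}

We will use the following known obstruction. If $\Gamma$ is an infinite finitely presented sofic group with $\beta_1^{(2)}(\Gamma) = 0$, then $L(\Gamma)$ is strongly $1$-bounded \cite{sofic}. A free product of two diffuse algebras which embed into $R^\omega$ is never strongly $1$-bounded \cite{jung, hayes}. So for such a group, $L(\Gamma)$ is not a free product of two diffuse algebras.

\begin{proof}[Proof of Theorem $\ref{stallingsvN}$]
The implication $(2) \Longrightarrow (3)$ is trivial, and we have just recalled $(3) \Longrightarrow (1)$ for sofic groups. Assume $(1)$. Then $\Gamma$ is non-amenable. Identify the space of cocycles with $\ker d \subset \ell^2_\R(\Gamma)^\Sigma$, and let $q$ be the orthogonal projection onto it. The coboundaries form a proper closed subspace of $\ker d$, invariant under right translations. So for one of the basis vectors $\zeta$ supported at $e$, the cocycle $b = q\zeta$ is not a coboundary, hence is unbounded.

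Rescale $d$ so that $\|d\| \leq 1$. For $R \geq 1$, let $F_R$ be the polynomial of degree $R - 1$ defined by
\begin{equation*}
F_R(\sin^2\vartheta) = \Big(\frac{\sin R\vartheta}{R\sin\vartheta}\Big)^2.
\end{equation*}
We have $F_R(0) = 1$ and $0 \leq F_R(x) \leq \min(1, R^{-2}x^{-1})$ on $(0, 1]$. Since $d$ is a matrix over $\R\Gamma$, there is a constant $L$ such that $F_R(d^*d)\zeta$ is supported in the ball of radius $LR$. Therefore
\begin{equation*}
\sum_{s \in \Sigma}\sum_{|k| > LR}|b_s(k)|^2 \leq \|(q - F_R(d^*d))\zeta\|^2 \leq \int_{(0, 1]}\min(1, R^{-4}x^{-2}) \, {\rm d}\mu(x).
\end{equation*}
Multiply by $R$ and sum over $R$. As $\sum_R R\min(1, R^{-4}x^{-2}) = O(x^{-1})$, the cocycle $b$ has finite second moment. Theorem \ref{absorption} gives $(2)$.
\end{proof}

\subsection{Hyperbolic groups}

The cocycles in the next proposition are those of Bourdon \& Pajot \cite{BP}. We check their decay.

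\begin{prop}\label{boundary}
Let $\Gamma$ be a non-elementary hyperbolic group of conformal dimension less than $2$, and let $w \in \Gamma$ have infinite order. There is a cocycle $b$, unbounded on $\langle w \rangle$, such that $\sum_{|k| = n}|b_s(k)|^2$ decays exponentially in $n$, for any generator $s$.
\end{prop}

\begin{proof}
Let $\varrho$ be an Ahlfors $Q$-regular metric on $\partial\Gamma$, with $Q < 2$, quasisymmetric to a visual metric of parameter $\upsilon$. For $g \in \Gamma$, let $x_g$ be the endpoint of a geodesic ray from $e$ passing uniformly close to $g$. Let $B_g$ be the visual ball with center $x_g$ and radius $L\exp(-\upsilon|g|)$. We choose $L$ so large that $x_{gs} \in B_g$ for every generator $s$.

The balls $B_g$ with $|g| = n$ have overlap bounded independently of $n$. By quasisymmetry, $B_g$ contains a $\varrho$-ball of radius comparable to $\diam_\varrho B_g$. Ahlfors regularity then shows that $\sum_{|g| = n}(\diam_\varrho B_g)^Q$ is bounded. Quasisymmetries of uniformly perfect compact spaces are H\"older \cite[Chapter 11]{heinonen}, so $\max_{|g| = n}\diam_\varrho B_g$ decays exponentially. Since $Q < 2$, so does $\sum_{|g| = n}(\diam_\varrho B_g)^2$.

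Let $w^\pm \in \partial\Gamma$ be the fixed points of $w$. Put $f(g) = \varrho(x_g, w^-)$ and $b_g(k) = f(k^{-1}g) - f(k^{-1})$. Then $b$ satisfies the cocycle identity and $|b_s(k)| \leq \diam_\varrho B_{k^{-1}}$, whence the decay. Moreover $f(w^n) \to \varrho(w^+, w^-) > 0$ and $f(w^{-n}) \to 0$. Since $b_{w^n}(w^j) = f(w^{n - j}) - f(w^{-j})$, we get $\|b_{w^n}\|_2 \to \infty$.
\end{proof}

Corollary \ref{hyperbolic} follows from Proposition \ref{boundary} and Theorem \ref{absorption}.

\begin{proof}[Proof of Corollary $\ref{kleinian}$]
If $\Gamma$ is not cocompact, the spherical metric on its limit set is Ahlfors regular of dimension less than $2$ \cite{sullivan, tukia}. So Corollary \ref{hyperbolic} applies. If $\Gamma$ is cocompact, it is finitely presented and residually finite, and $\beta_1^{(2)}(\Gamma) = 0$ \cite{luck}. The obstruction recalled above applies.
\end{proof}

\section{Further results for AFP over abelian subalgebras}\label{afp}

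\subsection{Preliminaries}

Denote by $\mathcal{C}$ the class of finitely generated subgroups of torsion-free groups which are hyperbolic relative to finitely many finitely generated abelian subgroups. It contains the torsion-free hyperbolic groups and the limit groups \cite{dahmani}. We use the following standard facts about a group $\Gamma \in \mathcal{C}$. For (a), (b) and (c), we refer to \cite{osin, DGO}.
\begin{enumerate}
\item[(a)] The centralizer of a non-trivial element is free abelian and malnormal.
\item[(b)] Cyclic subgroups are undistorted. Two non-commuting elements have powers which freely generate a free group.
\item[(c)] Every non-abelian subgroup contains infinitely many non-trivial elements with cyclic centralizer in $\Gamma$, no two of which have conjugate non-trivial powers.
\item[(d)] $\Gamma$ has the rapid decay property \cite{DS}. Thus the space $H^\infty(\Gamma)$ of functions $a$ with $\sum_k|k|^n|a(k)|^2 < \infty$ for all $n$ is a $\ast$-subalgebra of $C^*_r(\Gamma)$, with norm convergent Fourier series. A matrix over $H^\infty(\Gamma)$ which is invertible over $C^*_r(\Gamma)$ is invertible over $H^\infty(\Gamma)$ \cite{jolissaint}.
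\end{enumerate}

Write $\mathcal{A}(\Gamma)$ for the real elements of $H^\infty(\Gamma)$. A cocycle is \emph{smooth} if it takes values in $\mathcal{A}(\Gamma)$. Such a cocycle has finite second moment. We say that it is \emph{inner on} $w$ if $b_w \in (u_w - 1)\mathcal{A}(\Gamma)$. It is then bounded on $\langle w \rangle$, and inner on all powers and conjugates of $w$. For $w \neq e$, the \emph{periods} of $b$ on $w$ are the sums
\begin{equation*}
\operatorname{per}_w(b, k) = \sum_{n \in \Z}b_w(w^nk), \quad k \in \Gamma.
\end{equation*}

\begin{prop}\label{periods}
Let $\Gamma \in \mathcal{C}$, $w \neq e$, and let $b$ be a smooth cocycle. If all periods of $b$ on $w$ vanish, then $b$ is inner on $w$. This is always the case if the centralizer of $w$ is not cyclic.
\end{prop}

\begin{proof}
If $k$ is a shortest element of $\langle w \rangle k$, then $|w^nk| \geq \max(|k|, |w^n|/2)$. By (b), $1 + |w^nk|$ is thus comparable to $1 + |n| + |k|$, uniformly in $n$ and $k$. In particular the periods converge absolutely, and tend to $0$ at infinity in $\langle w \rangle \backslash \Gamma$. If they all vanish, then
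\begin{equation*}
\xi(k) := \sum_{n \geq 1}b_w(w^nk) = -\sum_{n \leq 0}b_w(w^nk)
\end{equation*}
belongs to $\mathcal{A}(\Gamma)$: use the first expression on the positive half of each coset, and the second one on the negative half. Moreover $b_w = (u_w - 1)\xi$.

Assume that $\langle w, z \rangle \simeq \Z^2$. From $b_{wz} = b_{zw}$ we get $(u_z - 1)b_w = (u_w - 1)b_z$. So $\operatorname{per}_w(b, z^mk)$ does not depend on $m$. The cosets $\langle w \rangle z^mk$ are distinct, hence this period is zero.
\end{proof}

\begin{df}
\emph{A group $\Gamma \in \mathcal{C}$ \emph{has enough cocycles} if for every $w \neq e$ with cyclic centralizer, some smooth cocycle is unbounded on $\langle w \rangle$.}
\end{df}

By Proposition \ref{boundary}, non-elementary torsion-free hyperbolic groups of conformal dimension less than $2$ have enough cocycles.

\begin{prop}\label{interpolation}
Assume that $\Gamma \in \mathcal{C}$ has enough cocycles. Let $c \neq e$ generate a maximal abelian subgroup. Let $F \subset \Gamma$ be a finite set, no element of which is conjugate into $\langle c \rangle$. Then there is a smooth cocycle $b$ such that $b_c = 1$ and $b$ is inner on every element of $F$.
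\end{prop}

\begin{proof}
By Proposition \ref{periods}, we may discard the elements of $F$ with non-cyclic centralizer. Replace the others by generators of their centralizers and remove repetitions. We get $w_1 = c, w_2, \dots, w_m$ generating pairwise non-conjugate maximal abelian subgroups. For each $j$, some smooth cocycle $b^j$ has a non-zero period on $w_j$, again by Proposition \ref{periods}. After a right translation, $\operatorname{per}_{w_j}(b^j, e) \neq 0$. Consider the $m \times 2m$ matrix over $\mathcal{A}(\Gamma)$
\begin{equation*}
X = \Big[ \, (b^j_{w_i})_{i, j} \;\Big|\; \operatorname{Diag}(u_{w_i} - 1) \, \Big].
\end{equation*}

We show that $XX^*$ is invertible over $C_r^*(\Gamma)$. If not, there are vectors $\xi_1, \dots, \xi_m$ in some representation of $C^*_r(\Gamma)$, not all zero, such that
\begin{equation}\label{kernel}
u_{w_i}\xi_i = \xi_i, \; \forall i, \qquad \sum_i(b^j_{w_i})^*\xi_i = 0, \; \forall j.
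\end{equation}

In such a representation, vectors fixed by two non-commuting elements are orthogonal. Indeed, by (b) we may assume that these elements $x, y$ freely generate a free group. Put $P_x = \frac1n\sum_{l = 1}^nu_x^l$ and define $P_y$ likewise. On $\ell^2(\langle x, y \rangle)$, let $q$ be the projection onto the reduced words beginning with $x^{\pm1}$. By disjointness of translates, $\|P_x(1 - q)\|$ and $\|P_y^*q\|$ are at most $n^{-1/2}$. Hence $\|P_xP_y\| \leq 2n^{-1/2}$ in $C_r^*(\Gamma)$, which gives the orthogonality.

By (a), it follows that $\langle \xi_i, u_g\xi_j \rangle = 0$, unless $i = j$ and $g \in \langle w_j \rangle$. Pairing the second equation of (\ref{kernel}) with $\xi_j$, we find $\operatorname{per}_{w_j}(b^j, e)\|\xi_j\|^2 = 0$ for all $j$, a contradiction.

By (d), $X^*(XX^*)^{-1}$ is a right inverse of $X$ over $\mathcal{A}(\Gamma)$. Let $(a_1, \dots, a_{2m})$ be its first column. Then $b_g = \sum_{j \leq m}b^j_ga_j + (u_g - 1)a_{m + 1}$ is the required cocycle.
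\end{proof}

\subsection{Removing one amalgamation}

Let $G$ be a finitely generated group and $\langle v \rangle \simeq \Z$. Apply Theorem \ref{flow} with $A = L(\langle v \rangle)$, $S = -\ri\log u_v$ (principal branch) and $t = 1$. For any cocycle $b$ on $G$ with finite second moment, we get an automorphism $\alpha$ of $L(G \ast \langle v \rangle)$ such that
\begin{equation}\label{move}
\alpha(u_g) = u_{vg} \mbox{ if } b_g = 1, \qquad \alpha(u_g) = u_g \mbox{ if } b_g = 0.
\end{equation}
The point is that $vg$ generates a free factor: $G \ast \langle v \rangle = G \ast \langle vg \rangle$.

\begin{theo}\label{complement}
The conclusion of Theorem $\ref{amalgam}$ holds for every non-abelian $\Gamma \in \mathcal{C}$ with enough cocycles.
\end{theo}

\begin{proof}
The group $\Gamma$ is ICC by (a) and non-amenable by (b). Write $C = \langle c \rangle$. By (c), there is a maximal abelian subgroup $\langle w \rangle$ not conjugate to $C$. Proposition \ref{interpolation} gives a smooth cocycle with $b_w = 1$, inner on $c$. It is unbounded since $\|b_{w^n}\|_2^2 = n$. Subtracting a coboundary, we may assume that it vanishes on $C$. By Theorem \ref{absorption},
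\begin{equation*}
\big(L(C) \subset L(\Gamma)\big) \simeq \big(L(C) \subset L(\Gamma \ast \langle v \rangle) \ast L(\F_\infty)\big).
\end{equation*}
Proposition \ref{interpolation} also gives a smooth cocycle equal to $1$ at $c$. By (\ref{move}), we may replace $L(C)$ by $L(\langle vc \rangle)$ on the right hand side. This subalgebra has the free complement $L(\Gamma) \ast L(\F_\infty) \simeq L(\Gamma)$. The last assertion follows since $(L(\Gamma) \ast L(\Z)) \ast_{L(\Z)} P = L(\Gamma) \ast P$.
\end{proof}

\subsection{Cyclic hierarchies and limit groups}

Let $\mathcal{C}_0$ be the smallest subclass of $\mathcal{C}$ which contains the abelian groups of $\mathcal{C}$ and has the following closure property. If $\Gamma \in \mathcal{C}$ is obtained from groups in $\mathcal{C}_0$ by a free product, or by an amalgamated product or HNN extension over an infinite cyclic subgroup, then $\Gamma \in \mathcal{C}_0$.

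By Sela's theorem \cite[Theorem 4.1]{sela}, a limit group is obtained by finitely many such operations from free groups, free abelian groups and surface groups. Hyperbolic surface groups split over $\Z$ with free vertex groups. So every limit group belongs to $\mathcal{C}_0$. The next result therefore proves Theorem \ref{limit} and, with Theorem \ref{complement}, completes the proof of Theorem \ref{amalgam}.

\begin{theo}\label{hierarchy}
Every $\Gamma \in \mathcal{C}_0$ has enough cocycles and satisfies $L(\Gamma \ast \F_\infty) \simeq L(\F_\infty)$. If $\Gamma$ is not abelian, then $L(\Gamma) \simeq L(\F_2)$.
\end{theo}

\begin{proof}
We prove the first sentence by induction. It holds for free abelian groups, since $L(\Z^n) \simeq L(\Z)$ for $n \geq 1$.

Let $\Gamma = G \ast H$, where $G$ and $H$ satisfy the statement. The isomorphism is clear. Cocycles on $G$ or $H$ extend by zero on the other factor, which handles the elements conjugate into $G$ or $H$. The cocycle equal to $u_g - 1$ for $g \in G$ and to $0$ on $H$ has squared norm twice the number of $G$-syllables. This handles all other elements.

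{\bf Step (1) : Normalizing a cyclic splitting.}

We may assume that $\Gamma$ has one of the two forms
\begin{equation*}
\Gamma = G \ast_{c = c'} H \quad \mbox{or} \quad \Gamma = \langle G, t \mid tc't^{-1} = c \rangle,
\end{equation*}
where $G$ and $H$ satisfy the statement, $\langle c \rangle$ is maximal abelian in $G$, and in the second case $c'$ is not conjugate into $\langle c \rangle$ inside $G$.

Indeed, suppose that $x \notin \langle c \rangle$ and $x' \notin \langle c' \rangle$ centralize $c$ and $c'$ in their respective vertex groups. Then $x$ and $x'$ (resp. $x$ and $tx't^{-1}$) both centralize $c$, and do not commute by the normal form theorem. This contradicts (a). By symmetry, we may thus take $\langle c \rangle$ maximal abelian in $G$. In the HNN case, suppose that $c'$ is conjugate into $\langle c \rangle$ inside $G$. Changing $t$, we get $tc^nt^{-1} = c$. By (a), $t$ commutes with $c$ and $n = 1$. Then $\Gamma = G \ast_{\langle c \rangle} \Z^2$ has the first form.

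{\bf Step (2) : The group $\Gamma$ has enough cocycles.}

Note that $\mathcal{A}(G), \mathcal{A}(H) \subset \mathcal{A}(\Gamma)$. In the amalgamated case, a smooth cocycle on $\Gamma$ is a pair of $\mathcal{A}(\Gamma)$-valued cocycles on $G$ and $H$ which agree at $c = c'$. In the HNN case, it is an $\mathcal{A}(\Gamma)$-valued cocycle $b$ on $G$, together with $b_t \in \mathcal{A}(\Gamma)$ such that
\begin{equation}\label{hnn}
b_c - u_tb_{c'} = (1 - u_c)b_t.
\end{equation}
Let $w \in \Gamma \setminus \{e\}$ have cyclic centralizer. We are free to conjugate $w$, so one of the following three cases occurs.

{\bf First case: $\Gamma$ is an amalgamated product and $w \in H$.} Take a smooth cocycle $b$ on $H$, unbounded on $\langle w \rangle$. By Proposition \ref{interpolation}, there is a smooth cocycle $f$ on $G$ with $f_c = 1$. Extend $b$ by $fb_{c'}$ on $G$.

{\bf Second case: $w \in G$ is not conjugate into $\langle c \rangle$ inside $G$.} Take a smooth cocycle $b$ on $G$, unbounded on $\langle w \rangle$. By Proposition \ref{interpolation}, take $f$ with $f_c = 1$, inner on $w$, and in the HNN case also satisfying $f_{c'} = (u_{c'} - 1)a$ with $a \in \mathcal{A}(G)$. In the amalgamated case, $b - fb_c$ extends by zero on $H$. In the HNN case, put $y = u_tb_{c'} - b_c$. Then $b + fy$ satisfies (\ref{hnn}), with the value $u_tay$ at $t$. Both cocycles are unbounded on $\langle w \rangle$.

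{\bf Third case: $w$ is hyperbolic on the Bass-Serre tree.} We may assume that its axis contains the base edge $\epsilon_0$, whose stabilizer is $\langle c \rangle$. Let $\epsilon_1$ be the other edge of the axis at the vertex $G$. Its stabilizer is generated by an element $c''$ of the form $xcx^{-1}$ with $x \in G \setminus \langle c \rangle$ or, in the HNN case, $xc'x^{-1}$ with $x \in G$. By (a) and Step (1), $c$ and $c''$ do not commute.

By (c) and Proposition \ref{interpolation}, there is a smooth cocycle $b$ on $G$ which is unbounded on $\langle c, c'' \rangle$, inner on $c$, and in the HNN case inner on $c'$. Subtracting a coboundary, we may assume $b_c = 0$. Extend $b$ by zero on $H$, resp. by $b_t = u_ta$ where $b_{c'} = (u_{c'} - 1)a$.

Consider the affine action $g \cdot \xi = u_g\xi + b_g$ of $\Gamma$ on $\ell^2(\Gamma)$. The stabilizer of any edge $\epsilon$ has a fixed point $\xi_\epsilon$. This point is unique because the stabilizer is infinite, so $\xi_{g\epsilon} = g \cdot \xi_\epsilon$. For the edges at the vertex $G$ we have $\xi_\epsilon \in \ell^2(G)$, and for the edges at the vertex $H$ we have $\xi_\epsilon = 0$. Thus $\xi_\epsilon - \xi_{\epsilon'}$ lies in $\ell^2(gG)$ if the two edges meet at $gG$, and is zero if they meet at $gH$. The increments of $\xi_\epsilon$ along the axis are therefore pairwise orthogonal. Moreover $\xi_{\epsilon_0} \neq \xi_{\epsilon_1}$, since $b$ is unbounded on $\langle c, c'' \rangle$. It follows that
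\begin{equation*}
\|w^n \cdot \xi_{\epsilon_0} - \xi_{\epsilon_0}\|_2^2 \geq n\|\xi_{\epsilon_1} - \xi_{\epsilon_0}\|_2^2 \to \infty,
\end{equation*}
so $b$ is unbounded on $\langle w \rangle$.

{\bf Step (3) : Using the flow to remove the edge.}

In the amalgamated case, Proposition \ref{interpolation} and (\ref{move}) give an automorphism of $L(G \ast \langle v \rangle)$ sending $u_c$ to $u_{vc}$. Hence
\begin{equation*}
L(\Gamma \ast \Z) = L(G \ast \langle v \rangle) \ast_{u_c = u_{c'}} L(H) \simeq L(G \ast \langle v \rangle) \ast_{u_{vc} = u_{c'}} L(H) = L(G \ast H).
\end{equation*}

In the HNN case, take a smooth cocycle on $G$ with $b_c = 1$ and $b_{c'} = (u_{c'} - 1)a$. Extend it to $G \ast \langle z \rangle$ by $b_z = u_za$. It then vanishes at $d := zc'z^{-1}$. Put $\tilde{G} = G \ast \langle z \rangle \ast \langle v \rangle$. By (\ref{move}), some automorphism of $L(\tilde{G})$ sends $(u_c, u_d)$ to $(u_{vc}, u_d)$. Each of the pairs $(c, d)$ and $(vc, d)$ freely generates a free group. Amalgamate $\tilde{G}$ with the free group $\langle x, y \rangle$ by identifying one of these pairs with $(yxy^{-1}, x)$. The two resulting groups have isomorphic von Neumann algebras. They are
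\begin{equation*}
\langle \tilde{G}, y \mid c = ydy^{-1} \rangle \simeq \Gamma \ast \F_2 \quad \mbox{and} \quad \langle \tilde{G}, y \mid vc = ydy^{-1} \rangle \simeq G \ast \F_2.
\end{equation*}
In both cases, the induction hypothesis yields $L(\Gamma \ast \F_\infty) \simeq L(\F_\infty)$. This ends the induction.

Finally, let $\Gamma \in \mathcal{C}_0$ be non-abelian. It is ICC and non-amenable, and by (c) it has an unbounded smooth cocycle. Theorem \ref{absorption} gives $L(\Gamma) \simeq L(\Gamma \ast \F_\infty) \simeq L(\F_\infty)$. The same holds for $\F_2 \in \mathcal{C}_0$, so that $L(\Gamma) \simeq L(\F_2)$.
\end{proof}

\end{document}
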